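\documentclass[11pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\wM}{\widetilde M}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Spectral rigidity in nonpositive curvature]{Spectral rigidity for nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth family of nonpositively curved metrics on a closed manifold is trivial as soon as its marked length spectrum, its length spectrum or its Laplace spectrum is constant. Nothing is assumed about the dimension, the rank or the geodesic flow. This extends the theorems of Guillemin--Kazhdan and Croke--Sharafutdinov from negative to nonpositive curvature. The Liv\v sic theorem is not available in this setting, and we replace it by an argument from coarse marked length spectrum rigidity.
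\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, with fundamental group $\Ga$ and universal cover $\wM$. Its \emph{marked length spectrum} is the function
\[
\ell_g(\ga)=\min_{x\in\wM}d_g(x,\ga x),\qquad \ga\in\Ga .
\]
Its \emph{length spectrum} is the set of nonzero values of $\ell_g$. The conjecture of Burns and Katok \cite{BK85} predicts that $\ell_g$ determines a negatively curved metric up to isometry. Otal \cite{Otal} and Croke \cite{Croke} proved it for surfaces, and Hamenst\"adt \cite{Ham99} proved it when one of the metrics is locally symmetric. See \cite{BM} for a survey.

In nonpositive curvature and dimension at least three, the general results have been coarse. Nguyen and Wang \cite{NW} showed that if $\Ga$ is relatively hyperbolic, then two nonpositively curved metrics with the same marked length spectrum have distance functions on $\wM$ that differ by a bounded amount. Wan, Xu and Yang \cite{WXY} extended this to actions with contracting elements. Such a bound says nothing about the local geometry. In particular it leaves open whether a metric can be deformed without changing its spectrum.

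\begin{definition}
A smooth family $(g_s)_{s\in[0,1]}$ of metrics on $M$ is \emph{trivial} if there is a smooth family of diffeomorphisms $\psi_s$ with $\psi_0=\mathrm{id}$ and $\psi_s^*g_s=g_0$.
\end{definition}

\begin{question}\label{ques:main}
Can a nontrivial family of nonpositively curved metrics on a closed manifold have constant marked length spectrum, or constant Laplace spectrum?
\end{question}

Our main result shows that it cannot.

\begin{theorem}\label{thm:main}
Let $(g_s)_{s\in[0,1]}$ be a smooth family of metrics of nonpositive sectional curvature on a closed manifold $M$. The following are equivalent.
\begin{enumerate}
\item The Laplace spectrum of $g_s$ does not depend on $s$.
\item The length spectrum of $g_s$ does not depend on $s$.
\item The marked length spectrum of $g_s$ does not depend on $s$.
\item The family is trivial.
\end{enumerate}
\end{theorem}

We deduce it from an infinitesimal statement. There only one metric has a curvature assumption, and only a lower bound on lengths is used.

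\begin{theorem}\label{thm:inf}
Let $(M,g)$ be a closed manifold of nonpositive sectional curvature, and let $f$ be a smooth symmetric $2$-tensor. Suppose there are $C_0,s_0>0$ such that
\begin{equation}\label{eq:hyp}
\ell_{g+sf}(\ga)\ge(1-C_0s^2)\,\ell_g(\ga)\qquad\text{for all }\ga\in\Ga\text{ and }|s|<s_0 .
\end{equation}
Then $f=\mathcal L_Vg$ for a smooth vector field $V$.
\end{theorem}

Some curvature assumption is needed: Gordon and Wilson \cite{GW} constructed nontrivial Laplace isospectral families on nilmanifolds. Nor can the family in (1) or (2) be replaced by a pair of metrics, because of the isospectral hyperbolic surfaces of Vign\'eras \cite{Vig}.

The following cases of Question \ref{ques:main}, or of closely related questions, were known.
\begin{enumerate}
\item Guillemin and Kazhdan \cite{GK} settled negatively curved surfaces. Croke and Sharafutdinov \cite{CS} settled negative curvature in all dimensions.
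\item Guillarmou and Lefeuvre \cite{GL} proved local marked length spectrum rigidity for nonpositively curved metrics with Anosov geodesic flow. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO} recently proved local rigidity of the unmarked spectrum for negatively curved metrics with exponentially separated lengths.
\item Nonpositively curved surfaces of higher genus are determined by their marked length spectrum, by Croke \cite{Croke} and Croke--Fathi--Feldman \cite{CFF}.
\item Flat metrics are locally determined by their Laplace spectrum, by Kuwabara \cite{Kuw}. In higher rank, Croke, Eberlein and Kleiner \cite{CEK} proved rigidity under a continuous conjugacy of the geodesic flows.
\end{enumerate}
To our knowledge, there was no general result for rank one manifolds of dimension at least three whose geodesic flow is not Anosov. These include every rank one manifold whose fundamental group contains $\mathbb Z^2$, and so all the manifolds of \cite{NW} with non-hyperbolic fundamental group. Our theorems concern deformations. They do not settle the Burns--Katok conjecture, and they do not give local rigidity.

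\subsection*{Strategy of the proof}
Regard $f$ as a function on the unit tangent bundle $SM$, and let $X$ be the geodesic vector field. In negative curvature, the Liv\v sic theorem gives a smooth solution of $Xu=f$. The Pestov identity then shows that $u$ is linear on each fiber, which is the desired conclusion. The first step breaks down in nonpositive curvature, where a long geodesic need not be closely shadowed by a closed one.

We never solve this equation. Our starting point is the device of \cite{NW}: a bounded prefix and suffix turn any element of $\Ga$ into one whose axis is under control. The resulting error in length is bounded but not small. We make it small by prolonging a segment at both ends before closing it up. The prolongations create a new error, but they can be taken much shorter than the segment. An induction on scales then shows that the integral of $f$ over any geodesic segment of length $T$ is $O(T^\beta)$, for every $\beta>0$. This is Section \ref{sec:closing}.

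In Section \ref{sec:almost} we extend the estimate to paths whose Cartan development is nearly straight. Minimizing an action over all paths, in the manner of Ma\~n\'e's potential \cite{Mane}, gives functions $u$ for which $Xu-f$ is small in $L^1$ and whose horizontal gradient is under control. We know nothing about their vertical derivatives. In Section \ref{sec:rigidity} we show that this suffices, by applying the Pestov identity to finitely many Fourier modes at a time.

We close the introduction with the two problems that our method leaves open.

\begin{question}
Is every closed nonpositively curved manifold locally determined by its marked length spectrum among nonpositively curved metrics? Does Theorem \ref{thm:inf} remain true if \eqref{eq:hyp} is replaced by the vanishing of the integral of $f$ over every closed geodesic?
\end{question}

\section{On nonpositively curved manifolds}\label{sec:recap}

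From now on $(M,g)$ is closed, with sectional curvature in $[-b^2,0]$. Lengths, distances and connections refer to $g$ unless we say otherwise. Here are some rank one examples that are not Anosov.
\begin{enumerate}
\item Doubles of truncated cusped hyperbolic manifolds of dimension at least three, suitably smoothed. Their fundamental groups are relatively hyperbolic.
\item Nonpositively curved graph manifolds with more than one block. Their fundamental groups are not relatively hyperbolic.
\item Rank one manifolds containing a flat strip, even if the fundamental group is hyperbolic.
\end{enumerate}

We recall the four results that we will use. The first combines the rank rigidity theorem of Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS} with Eberlein's splitting theorems for lattices (see \cite{Eb}).

\begin{theorem}\label{thm:structure}
There is an isometric splitting $\wM=\mathbb R^r\times Y_0\times Y_1\times\dots\times Y_m$, where $Y_0$ is a point or a symmetric space of noncompact type, and $Y_1,\dots,Y_m$ have rank one. A finite index subgroup of $\Ga$ splits as $\mathbb Z^r\times\Ga_0\times\dots\times\Ga_m$. The group $\mathbb Z^r$ is a lattice of translations of $\mathbb R^r$ and acts trivially on each $Y_j$. The group $\Ga_i$ acts as a cocompact lattice on $Y_i$, by translations on $\mathbb R^r$, and trivially on $Y_j$ for $j\ne i$.
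\end{theorem}

\begin{lemma}[{\cite[Section III.3]{Bal95}}]\label{lem:rankone}
Let $\Lambda$ be a cocompact lattice of a rank one Hadamard manifold $Y$ of dimension at least two. Let $c$ be a geodesic that bounds no flat strip.
\begin{enumerate}
\item The action of $\Lambda$ on $\partial Y$ is minimal.
\item There are neighborhoods $U^\pm$ of $c(\pm\infty)$ in $Y\cup\partial Y$ such that every isometry $\varphi$ with $\varphi^{\pm1}c(0)\in U^\pm$ has an axis passing within distance $1$ of $c(0)$.
\end{enumerate}
\end{lemma}

Part (2) is the conjunction of Lemmas III.3.1 and III.3.2 of \cite{Bal95}. The next statement is the theorem of Abels, Margulis and Soifer. It applies to lattices by the Borel density theorem.

\begin{lemma}[\cite{AMS}]\label{lem:AMS}
Let $\Lambda$ be a lattice in the identity component of the isometry group of a symmetric space of noncompact type. There are a finite set $F\subset\Lambda$ and a compact set $\mathcal C$ of pairs of opposite Weyl chambers at infinity with the following property. For every $\ga\in\Lambda$ there is $h\in F$ such that $\ga h$ is $\mathbb R$-regular, and its repelling and attracting chambers form a pair in $\mathcal C$.
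\end{lemma}

Finally we recall the Fourier analysis on $SM$. All norms on $SM$ are taken with respect to the Liouville measure, and $\|\cdot\|$ is the $L^2$ norm. For a function $u$ on $SM$, we write $\nabla u(x,v)\in T_xM$ for its \emph{horizontal gradient}. It is obtained by moving $x$ and transporting $v$ parallelly. Thus $Xu=\ip{\nabla u}{v}$.

Let $\mathcal H_m\to M$ be the bundle of spherical harmonics of degree $m$ on the fibers of $SM$, with its Levi-Civita connection. A function $u$ decomposes as $\sum u_m$, where $u_m$ is a section of $\mathcal H_m$, and
\begin{equation}\label{eq:parseval}
\|\nabla u\|^2=\sum_m\|\nabla u_m\|^2 .
\end{equation}
We have $X=X_++X_-$, where $X_\pm$ maps sections of $\mathcal H_m$ to sections of $\mathcal H_{m\pm1}$. Each $X_\pm$ is $\nabla$ followed by a parallel bundle map of norm at most one. The function $f(x,v)=f_x(v,v)$ has components of degrees $0$ and $2$ only.

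The following inequality is the Pestov identity for a single mode, after two nonnegative terms are discarded. The method goes back to \cite{GK,CS}.

\begin{lemma}[{\cite[Section 3]{PSU}}]\label{lem:pestov}
If the sectional curvature is nonpositive, then every smooth section $w$ of $\mathcal H_m$ satisfies
\[
(2m+n-3)\|X_-w\|^2\le(2m+n-1)\|X_+w\|^2 .
\]
\end{lemma}

\section{Elements with good closing property}\label{sec:closing}

For an isometry $\ga$ of a Hadamard manifold, let $\Min(\ga)$ be the set where its displacement function is minimal.

\begin{definition}
We say that $\ga\in\Ga$ \emph{$R$-closes} a pair $(p,q)\in\wM\times\wM$ if there is $z\in\Min(\ga)$ with $d(z,p)\le R$ and $d(\ga z,q)\le R$.
\end{definition}

The first proposition plays the role of the perturbation results in \cite[Section 3]{NW}. In rank one it is a form of the extension lemma used in \cite{WXY}.

\begin{proposition}\label{prop:closing}
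There is $R\ge1$ such that every pair of points of $\wM$ is $R$-closed by some element of $\Ga$.
\end{proposition}

\begin{proof}
Consider first one of the pairs $(Y,\Lambda)=(Y_i,\Ga_i)$ of Theorem \ref{thm:structure}. We claim that there are $o\in Y$, a finite set $F\subset\Lambda$ and $R_0>0$ such that
\begin{equation}\label{eq:dagger}
\forall\,\ga\in\Lambda\quad\exists\, h_1,h_2\in F:\qquad \Min(h_1\ga h_2)\cap B(o,R_0)\neq\emptyset .
\end{equation}

{\bfseries Case 1}: $Y$ is symmetric. After passing to a finite index subgroup, Lemma \ref{lem:AMS} applies. An $\mathbb R$-regular element translates the flat joining its two chambers, so this flat lies in its minimal set. The flats given by $\mathcal C$ all meet a fixed ball. This gives \eqref{eq:dagger}.

{\bfseries Case 2}: $Y$ has rank one. Take $c$ and $U^\pm$ as in Lemma \ref{lem:rankone}, and set $o=c(0)$. Choose open neighborhoods $V^\pm$ of $c(\pm\infty)$ with closures in the interior of $U^\pm$. By minimality and compactness there is a finite symmetric set $F\subset\Lambda$ such that each of the two families $\{hV^+\}_{h\in F}$ and $\{hV^-\}_{h\in F}$ covers $Y\cup\partial Y$ outside a compact subset of $Y$. So if $d(o,\ga o)$ is large, there are $h_1,h_2\in F$ with $h_1\ga o\in V^+$ and $h_2^{-1}\ga^{-1}o\in V^-$. Put $\varphi=h_1\ga h_2$. The points $\varphi o$ and $\varphi^{-1}o$ are at bounded distance from these two points. Hence they lie in $U^+$ and $U^-$ once $d(o,\ga o)$ is large enough, and Lemma \ref{lem:rankone} applies. The finitely many remaining $\ga$ are handled by increasing $R_0$.

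Now let $p,q\in Y$. Choose $h,\ga\in\Lambda$ with $ho$ near $p$ and $h\ga o$ near $q$. Let $\varphi=h_1\ga h_2$ and $z_0\in\Min(\varphi)\cap B(o,R_0)$ be given by \eqref{eq:dagger}. The conjugate of $\varphi$ by $hh_1^{-1}$ has $z=hh_1^{-1}z_0$ in its minimal set, and it maps $z$ to $h\ga h_2z_0$. These two points are at bounded distance from $p$ and $q$.

For $p,q\in\wM$, make this choice in each factor $Y_i$ and multiply the resulting elements. Then multiply by an element of $\mathbb Z^r$ so that the translation of $\mathbb R^r$ is within bounded distance of the Euclidean component of $q-p$. The minimal set of a product isometry is the product of the minimal sets, so the proposition follows.
\end{proof}

For the rest of this section and in the next one, $f$ satisfies \eqref{eq:hyp}. The letters $C,C_1,c_0$ denote positive constants that depend only on $g,f,C_0$ and, once it is introduced, on the exponent $\beta$. The value of $C$ may change from line to line. Paths are piecewise smooth and have unit speed. For a path $\sigma$ of length $|\sigma|$, we put
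\[
I(\sigma)=\int f(\dot\sigma,\dot\sigma)\,dt,\qquad A(T)=\sup\{|I(\sigma)|:\ \sigma\text{ is a geodesic},\ |\sigma|\le T\}.
\]
If $\sigma$ is a path in $\wM$, then $d(\sigma)$ denotes the distance between its endpoints.

\begin{proposition}\label{prop:basic}
For every path $\sigma$ in $\wM$, every $L\ge2R$ and every small $|s|$,
\[
s\,I(\sigma)\ \ge\ -2\bigl(|\sigma|-d(\sigma)\bigr)-\frac CL-2|s|A(2L)-Cs^2\bigl(|\sigma|+L\bigr).
\]
\end{proposition}

\begin{proof}
Let $x,x'$ be the endpoints of $\sigma$. Prolong the geodesic $[x,x']$ by length $L$ beyond $x$ and beyond $x'$, reaching points $p$ and $q$. If $x=x'$, use any geodesic through this point. Let $\ga$ and $z$ be given by Proposition \ref{prop:closing} for the pair $(p,q)$. Let $\sigma_1=[z,x]$ and $\sigma_2=[x',\ga z]$. Both have length at most $2L$.

By comparison, each of the angles $\angle_x(z,p)$, $\angle_{x'}(z,p)$ and $\angle_{x'}(\ga z,q)$ is at most $\theta=\arcsin(R/L)$. The function $d(x',\cdot)$ is convex along $\sigma_1$, and $d(z,\cdot)$ is convex along $\sigma_2$. Therefore
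\[
d(z,x')\ge d(\sigma)+|\sigma_1|\cos\theta,\qquad d(z,\ga z)\ge d(z,x')+|\sigma_2|\cos2\theta .
\]
Since $z\in\Min(\ga)$ and $L\theta^2\le C/L$, we obtain
\begin{equation}\label{eq:straight}
\ell_g(\ga)\ge d(\sigma)+|\sigma_1|+|\sigma_2|-C/L .
\end{equation}

The concatenation $\sigma_1\sigma\sigma_2$ joins $z$ to $\ga z$. We estimate its length for $g+sf$ using $\sqrt{1+t}\le1+t/2$. With \eqref{eq:hyp}, this gives
\[
(1-C_0s^2)\,\ell_g(\ga)\le|\sigma_1|+|\sigma|+|\sigma_2|+\frac s2\bigl(I(\sigma_1)+I(\sigma)+I(\sigma_2)\bigr).
\]
It remains to use \eqref{eq:straight}, $\ell_g(\ga)\le|\sigma|+4L$ and $|I(\sigma_i)|\le A(2L)$.
\end{proof}

The term $A(2L)$ is an error of the same kind as the quantity being estimated, but on a scale that we are free to choose. We exploit this next.

\begin{proposition}\label{prop:growth}
Let $0<\beta<1/2$.
\begin{enumerate}
\item $A(T)\le CT^\beta$ for all $T\ge1$.
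\item $\int_{SM}f=0$.
\item For every small $s>0$ and every path $\sigma$ in $\wM$,
\[
s\,I(\sigma)\ge-2\bigl(|\sigma|-d(\sigma)\bigr)-Cs^2|\sigma|-Cs^{1-\beta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $k\ge2$ with $k^\beta\ge2$. Let $T$ be large and let $\sigma$ be a geodesic with $|\sigma|\le T$. We apply Proposition \ref{prop:basic} with $L=T/2k$ and with both values $s=\pm1/T$. After multiplying by $T$, we get
\[
A(T)\le2A(T/k)+Ck .
\]
Iterating this about $\log T/\log k$ times proves (1).

The Liouville measure is invariant under the geodesic flow. Hence $T\,|\int_{SM}f|\le CA(T)$ for all $T$, and (2) follows from (1). For (3), take $L=1/s$ in Proposition \ref{prop:basic} and use (1).
\end{proof}

\section{Almost solutions of the transport equation}\label{sec:almost}

\begin{definition}
A \emph{horizontal path} is a pair $(\sigma,v)$, where $\sigma:[0,L]\to M$ is a path and $v$ is a parallel unit vector field along $\sigma$. Its \emph{excess} is
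\[
\cE=\int_0^L\bigl(1-\ip{\dot\sigma}{v}\bigr)\,dt=\frac12\int_0^L|\dot\sigma-v|^2\,dt .
\]
\end{definition}

The excess measures how far the Cartan development of $\sigma$ is from a straight segment. Holonomy can build up along a long path, so small excess does not always mean that a lift of $\sigma$ is almost minimizing. It does mean this on scales up to $1/\cE$.

\begin{lemma}\label{lem:development}
There are $c_0,C>0$ such that every horizontal path with $\cE\le c_0$ and $L\cE\le c_0$ satisfies $L-d(\sigma)\le C\cE$, where $\sigma$ is lifted to $\wM$.
\end{lemma}

\begin{proof}
Let $c$ be a complete geodesic through the endpoints of $\sigma$, and let $\rho$ be the distance to $c$. Let $\pi:\wM\to\mathbb R$ be the parameter of the nearest point on $c$. The function $\rho^2/2$ is smooth. Its Hessian $H$ satisfies, for every tangent vector $w$,
\begin{equation}\label{eq:H}
\max\Bigl\{d\rho(w)^2,\ \tfrac12\bigl(|w|^2-d\pi(w)^2\bigr)\Bigr\}\le H(w,w)\le(1+b\rho)|w|^2 .
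\end{equation}
The first lower bound holds off $c$ because $\rho$ is convex. The upper bound holds because half the squared distance to the foot point touches $\rho^2/2$ from above. For the second lower bound, parametrize the perpendicular from $c$ by $[0,1]$. Let $J$ be the Jacobi field of the variation through perpendiculars with $J(1)=w$. Then $|J(0)|=|d\pi(w)|$, $\ip{J'}{J}(0)=0$ and $\ip{J'}{J}(1)=H(w,w)$. The function $\ip{J'}{J}$ is nondecreasing, so
\[
0\le|w|^2-d\pi(w)^2=2\int_0^1\ip{J'}{J}\le2H(w,w).
\]

Write $e=\dot\sigma-v$ and $Z=\max\rho\circ\sigma$. The gradient of $\rho^2/2$ vanishes at both ends of $\sigma$, and $v$ is parallel. Hence $\int H(\dot\sigma,v)\,dt=0$, that is, $\int H(\dot\sigma,\dot\sigma)=\int H(\dot\sigma,e)$. By the Cauchy--Schwarz inequality,
\[
\int H(\dot\sigma,\dot\sigma)\,dt\le\int H(e,e)\,dt\le2(1+bZ)\,\cE .
\]
The first lower bound in \eqref{eq:H} now gives $Z^2\le2(1+bZ)L\cE$. So $Z\le1$ if $c_0$ is small. With $\dot\pi=d\pi(\dot\sigma)$, the second lower bound gives
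\begin{equation}\label{eq:pidot}
\int(1-\dot\pi^2)\,dt\le C\cE .
\end{equation}
In particular, the set $B=\{|\dot\pi|\le3/4\}\cup\{|e|\ge1/4\}\subset[0,L]$ has measure at most $C\cE$.

It remains to control the sign of $\dot\pi$. Put $\mu(t)=d\pi(v(t))$. Then $|\mu-\dot\pi|\le|e|$, so $\{|\mu|\le1/2\}\subset B$. Since $M$ is compact, $\Hess\pi$ is bounded on $\{\rho\le1\}$, uniformly in $c$. Hence $\mu$ is $C$-Lipschitz. If $c_0$ is small, then $\mu$ cannot take both of the values $\pm1/2$. After reversing $c$ if necessary, we have $\mu>-1/2$ everywhere, and then $\{\dot\pi<0\}\subset B$. Where $\dot\pi\ge0$ we have $1-\dot\pi\le1-\dot\pi^2$. By \eqref{eq:pidot},
\[
L-d(\sigma)\le\int(1-\dot\pi)\,dt\le C\cE .\qedhere
\]
\end{proof}

We now remove the restriction on scales. Fix $0<\beta<1/2$. For small $s>0$, put $\delta=s^{1-\beta}$, so that $s\le\delta\le1$.

\begin{proposition}\label{prop:action}
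There is $C_1>0$ such that, for every small $s>0$, the action
\[
\mathcal A(\sigma,v)=\int_0^L\Bigl(s\,f(v,v)+C_1\bigl(1-\ip{\dot\sigma}{v}\bigr)+C_1\delta^2\Bigr)dt
\]
of every horizontal path is at least $-C_1\delta$.
\end{proposition}

\begin{proof}
Suppose first that $\cE\le c_0$ and $L\cE\le c_0$. We have
\[
s\,|f(\dot\sigma,\dot\sigma)-f(v,v)|\le Cs|\dot\sigma-v|\le C\bigl(s^2+|\dot\sigma-v|^2\bigr).
\]
So Proposition \ref{prop:growth}(3) and Lemma \ref{lem:development} give
\begin{equation}\label{eq:piece}
s\int f(v,v)\,dt\ge-C\bigl(\cE+\delta^2L+\delta\bigr).
\end{equation}
Call such a path \emph{full} if $\cE=c_0$ or $L\cE=c_0$. A full path satisfies $\delta\le C(\cE+\delta^2L)$. This is clear if $\cE=c_0$. If $L\cE=c_0$, it follows from $\cE+\delta^2L\ge2\delta\sqrt{L\cE}$. So for a full path, the last term in \eqref{eq:piece} can be absorbed in the other two.

Since $\cE\le2L$, the length of a full path is bounded below. Hence any horizontal path can be cut into finitely many full pieces, followed by one piece with $\cE\le c_0$ and $L\cE\le c_0$. Both $\cE$ and $L$ are additive, and summing \eqref{eq:piece} over the pieces proves the proposition.
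\end{proof}

The following proposition is our substitute for the Liv\v sic theorem.

\begin{proposition}\label{prop:almost}
For every small $s>0$ there is a bounded Borel function $u$ on $SM$ whose distributional horizontal gradient is bounded, and which satisfies
\[
\|u\|_{L^\infty}\le Cs^{-\beta},\qquad\|\nabla u\|\le Cs^{-\beta},\qquad\|Xu-f\|_{L^1}\le Cs^{1-2\beta}.
\]
\end{proposition}

\begin{proof}
Let $G(x,v)$ be the infimum of $\mathcal A$ over all horizontal paths ending at $(x,v)$, including the path of length zero. By Proposition \ref{prop:action}, $-C_1\delta\le G\le0$. A path ending at $x$ is determined by a frame at $x$ and by its development in $\mathbb R^n$. For a fixed development, the action depends continuously on the frame and on $v$. So $G$ is upper semicontinuous, and in particular Borel.

Along any horizontal path, $G$ increases by at most the action of that path. Let $W$ be a smooth unit vector field on an open subset of $M$. Applying this to $\pm W$, we see that $G$ is uniformly Lipschitz along the flow lines of the horizontal lift of $W$. Hence the distribution $\nabla G$ is a bounded function, and almost everywhere
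\[
\ip{\nabla G}{W}\le sf+C_1\bigl(1-\ip Wv\bigr)+C_1\delta^2 .
\]
Put $p=\nabla G/C_1$ and $\nu=sf/C_1+\delta^2$. Letting $W$ run through a countable dense family, we find that $|v+p|\le1+\nu$ almost everywhere. After squaring, this reads
\[
D:=2\nu+\nu^2-2\ip pv\ \ge\ |p|^2 .
\]

We integrate this over $SM$. The function $\ip pv=XG/C_1$ has integral zero, and so does $f$ by Proposition \ref{prop:growth}(2). Since $|\nu|\le C\delta$, we obtain
\[
\|p\|^2\le\|D\|_{L^1}=\int_{SM}(2\nu+\nu^2)\le C\delta^2 .
\]
Moreover $XG-sf=C_1(\delta^2+\nu^2/2-D/2)$, and the $L^1$ norm of this function is at most $C\delta^2$. The function $u=G/s$ has the required properties.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

The error in Proposition \ref{prop:almost} is small only in $L^1$. We will first convert it into an $L^2$ error on the low Fourier modes, by smoothing in the base.

\begin{proof}[Proof of Theorem \ref{thm:inf}]
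Take $\beta=1/(100n)$. For small $s>0$, let $u=\sum u_m$ be the function given by Proposition \ref{prop:almost}, and set
\[
K=s^{-8\beta},\qquad\varepsilon=s^{1/n}.
\]

{\bfseries Step 1}: smoothing. Let $\chi\ge0$ be a smooth radial function on $\mathbb R^n$ with integral one and support in the unit ball. Put $\chi_\varepsilon(z)=\varepsilon^{-n}\chi(z/\varepsilon)$. For a section $w$ of a bundle associated with $TM$, define
\[
(Q w)(x)=\int_{T_xM}P_z^{-1}w(\exp_xz)\,\chi_\varepsilon(z)\,dz,
\]
where $P_z$ is parallel transport along $t\mapsto\exp_x(tz)$, $0\le t\le1$. The operator $Q$ has a smooth kernel and commutes with parallel bundle maps. Its norm is at most $C$ on $L^2$, and at most $C\varepsilon^{-n/2}$ from $L^1$ to $L^2$. These bounds do not depend on the bundle.

We differentiate in $x$, keeping $z$ parallel. The velocity of $\exp_xz$ differs from the parallel transport of the velocity of $x$ by a relative error $O(\varepsilon^2)$. The infinitesimal holonomy of the resulting thin quadrilateral is an element of $\mathfrak{so}(n)$ of size $O(\varepsilon)$. It acts on $\mathcal H_m$ with norm $O(\varepsilon m)$. Hence a section $w$ of $\mathcal H_m$ of class $W^{1,2}$ satisfies
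\begin{equation}\label{eq:comm}
\|\nabla Qw-Q\nabla w\|\le C\varepsilon\bigl(\|\nabla w\|+m\|w\|\bigr).
\end{equation}
The same bound holds for the commutators of $Q$ with $X_\pm$.

Let $w_m=Qu_m$ and $w_{-1}=0$. For $0\le m\le K$, put
\[
r_m=X_+w_{m-1}+X_-w_{m+1}-f_m .
\]
This is the sum of $Q(Xu-f)_m$, of $Qf_m-f_m$, and of two commutators. On each fiber of $SM$, the projection onto $\mathcal H_m$ has norm at most $C(\dim\mathcal H_m)^{1/2}\le CK^n$ from $L^1$ to $L^2$. Also $\|Qf_m-f_m\|\le C\varepsilon$. By Proposition \ref{prop:almost} and \eqref{eq:comm},
\[
\|r_m\|\le CK^n\varepsilon^{-n/2}s^{1-2\beta}+C\varepsilon Ks^{-\beta}=CK^ns^{1/2-2\beta}+CKs^{1/n-\beta}.
\]
With our choice of $\beta$, this implies
\begin{equation}\label{eq:errors}
K^{1/4}\sum_{0\le m\le K}\|r_m\|\longrightarrow0\qquad\text{as }s\to0 .
\end{equation}

{\bfseries Step 2}: a mode with small gradient. By \eqref{eq:parseval}, there is an odd integer $N\in[5,K]$ with $\|\nabla u_N\|\le CK^{-1/2}s^{-\beta}$. By \eqref{eq:comm},
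\begin{equation}\label{eq:top}
K^{1/4}\|X_-w_N\|\le K^{1/4}\|\nabla w_N\|\le CK^{-1/4}s^{-\beta}+C\varepsilon K^{5/4}s^{-\beta}\longrightarrow0 .
\end{equation}

{\bfseries Step 3}: descending to degree one. Put $q_m=\bigl(\frac{2m+n-1}{2m+n-3}\bigr)^{1/2}$. Let $m$ be odd with $3\le m\le N-2$. Since $f_{m+1}=0$, Lemma \ref{lem:pestov} gives
\[
\|X_-w_m\|\le q_m\|X_+w_m\|\le q_m\bigl(\|X_-w_{m+2}\|+\|r_{m+1}\|\bigr).
\]
We have $\log q_m\le1/(2m-1)$. So the product of the $q_m$ over odd $m\in[3,K]$ is at most $CK^{1/4}$. By \eqref{eq:errors} and \eqref{eq:top},
\[
\|X_-w_3\|\le CK^{1/4}\Bigl(\|X_-w_N\|+\sum_{0\le m\le K}\|r_m\|\Bigr)\longrightarrow0 .
\]
It follows that $Xw_1-f=r_0+r_2-X_-w_3$ tends to zero in $L^2(SM)$.

The function $w_1$ has the form $2\ip{V_s}{v}$ for a smooth vector field $V_s$, and $Xw_1=(\mathcal L_{V_s}g)(v,v)$. Thus $\mathcal L_{V_s}g\to f$ in $L^2$ as tensors. By \cite{BE}, we can write $f=f'+\mathcal L_Vg$, where $V$ is smooth and $f'$ is orthogonal to all Lie derivatives of $g$. Then $f'$ is orthogonal to $f$, and so $f'=0$.
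\end{proof}

To pass from the Laplace spectrum to lengths we use the wave trace, as in \cite{DG}. Closed geodesics may be arbitrarily degenerate here, so the usual trace formula does not apply. We replace it by a positivity argument.

\begin{lemma}\label{lem:wave}
Let $(M,g)$ be closed and nonpositively curved, with Laplace eigenvalues $\lambda_j^2$. The singular support in $(0,\infty)$ of the distribution
\[
W(t)=\sum_j\frac{\sin(\lambda_jt)}{\lambda_j}
\]
is exactly the length spectrum of $g$. The term with $\lambda_j=0$ is read as $t$.
\end{lemma}

\begin{proof}
Let $E(t,x,y)$ be the kernel of $\sin(t\sqrt\Delta)/\sqrt\Delta$ on $\wM$. For $t>0$ it is supported in $\{d(x,y)\le t\}$. Since there are no conjugate points, Hadamard's parametrix is valid globally (see \cite{Ber} and \cite[Section 17.4]{Hor}). For $t>0$,
\[
E(t,x,y)=\sum_{j=0}^Na_j(x,y)\,\chi_+^{\,j-(n-1)/2}\bigl(t^2-d(x,y)^2\bigr)+R_N(t,x,y).
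\]
Here the $a_j$ are smooth and $a_0>0$. The remainder $R_N$ is supported in $\{d(x,y)\le t\}$, and it has as many continuous derivatives as we wish if $N$ is large. The distribution $\chi_+^\alpha$ equals $\tau_+^\alpha/\Gamma(\alpha+1)$ for $\alpha>-1$, and it is the derivative of $\chi_+^{\alpha+1}$ for all $\alpha$.

Summing over conjugacy classes, we have $W=\sum_{[\ga]}W_\ga$, where
\[
W_\ga(t)=\int_{Z(\ga)\backslash\wM}E(t,x,\ga x)\,dx
\]
and $Z(\ga)$ is the centralizer of $\ga$. The sum is locally finite. The term $W_1$ is smooth for $t>0$. For $\ga\ne1$, the function $d_\ga(x)=d(x,\ga x)$ is smooth and convex, and it is proper on $Z(\ga)\backslash\wM$. Its only critical value is $\ell_g(\ga)$. So $W_\ga$ vanishes for $0<t<\ell_g(\ga)$ and is smooth for $t>\ell_g(\ga)$. This proves one inclusion.

Let $\ell$ belong to the length spectrum, and suppose that $W$ is smooth near $\ell$. Then the finite sum $W^\ell$ of the $W_\ga$ with $\ell_g(\ga)=\ell$ is smooth near $\ell$, and it vanishes for $t<\ell$. Regard it as a function of $\tau=t^2$, and let $\Phi$ be its $n$-th primitive that vanishes for $\tau<\ell^2$. Then $\Phi$ vanishes to infinite order at $\ell^2$.

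On the other hand, for large $N$,
\[
\Phi(\tau)=\sum_{\ell_g(\ga)=\ell}\ \int_{Z(\ga)\backslash\wM}\ \sum_{j=0}^Na_j(x,\ga x)\,\chi_+^{\,j+(n+1)/2}\bigl(\tau-d_\ga^2\bigr)\,dx+O\bigl((\tau-\ell^2)^{3n}\bigr).
\]
When $\tau-\ell^2>0$ is small, the term $j=0$ dominates the others pointwise. So each integrand is at least $c\,(\tau-d_\ga^2)_+^{(n+1)/2}$ for some $c>0$. Moreover $\tau-d_\ga^2\ge(\tau-\ell^2)/2$ on a ball of radius comparable to $\tau-\ell^2$ about a point of $\Min(\ga)$. Hence $\Phi(\tau)\ge c'(\tau-\ell^2)^{(3n+1)/2}$ for some $c'>0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (4) implies (1), and (1) implies (2) by Lemma \ref{lem:wave}. For each $\ga\ne1$, the function $s\mapsto\ell_{g_s}(\ga)$ is continuous, and the length spectrum is a discrete set. So (2) implies (3).

Assume (3). Fix $t\in(0,1)$, and let $f=\dot g_t$. By Taylor's formula, $g_t+sf\ge(1-Cs^2)\,g_{t+s}$ for small $|s|$. Since $\ell_{g_{t+s}}=\ell_{g_t}$, condition \eqref{eq:hyp} holds for $g_t$ and $f$. By Theorem \ref{thm:inf}, $\dot g_t=\mathcal L_{V_t}g_t$ for some vector field $V_t$. We choose $V_t$ orthogonal to the Killing fields of $g_t$.

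Let $\mathcal D_tV=\mathcal L_Vg_t$. Then $V_t$ solves the elliptic equation $\mathcal D_t^*\mathcal D_tV_t=\mathcal D_t^*\dot g_t$. The kernel of $\mathcal D_t^*\mathcal D_t$ is the space of Killing fields. By Lawson and Yau \cite{LY}, its dimension is the rank of the center of $\Ga$, so it does not depend on $t$. Hence the solution $V_t$ is defined and smooth for $t\in[0,1]$. If $\psi_t$ is the flow of the time-dependent field $-V_t$, then $\frac d{dt}\psi_t^*g_t=0$. This proves (4).
\end{proof}

The verification of \eqref{eq:hyp} above used the curvature at only one value of the parameter. We therefore also obtain the following.

\begin{corollary}
Let $(g_s)_{|s|<1}$ be a smooth family of arbitrary Riemannian metrics on a closed manifold. Suppose that $g_0$ is nonpositively curved and that $\ell_{g_s}\ge\ell_{g_0}$ for all $s$. Then $\dot g_0=\mathcal L_Vg_0$ for a smooth vector field $V$.
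\end{corollary}

\begin{thebibliography}{DDMO26}

\bibitem[AMS95]{AMS}
H.~Abels, G.~A. Margulis, and G.~A. Soifer.
\newblock Semigroups containing proximal linear maps.
\newblock {\em Israel J. Math.}, 91:1--30, 1995.

\bibitem[Bal85]{Bal85}
W.~Ballmann.
\newblock Nonpositively curved manifolds of higher rank.
\newblock {\em Ann. of Math. (2)}, 122:597--609, 1985.

\bibitem[Bal95]{Bal95}
W.~Ballmann.
\newblock {\em Lectures on spaces of nonpositive curvature}.
\newblock DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[B\'er77]{Ber}
P.~B\'erard.
\newblock On the wave equation on a compact Riemannian manifold without conjugate points.
\newblock {\em Math. Z.}, 155:249--276, 1977.

\bibitem[BE69]{BE}
M.~Berger and D.~Ebin.
\newblock Some decompositions of the space of symmetric tensors on a Riemannian manifold.
\newblock {\em J. Differential Geom.}, 3:379--392, 1969.

\bibitem[BK85]{BK85}
K.~Burns and A.~Katok.
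\newblock Manifolds with nonpositive curvature.
\newblock {\em Ergodic Theory Dynam. Systems}, 5:307--317, 1985.

\bibitem[BM]{BM}
K.~Burns and V.~S. Matveev.
\newblock Open problems and questions about geodesics.
\newblock arXiv:1308.5417.

\bibitem[BS87]{BS}
K.~Burns and R.~Spatzier.
\newblock Manifolds of nonpositive curvature and their buildings.
\newblock {\em Publ. Math. IH\'ES}, 65:35--59, 1987.

\bibitem[Cro90]{Croke}
C.~Croke.
\newblock Rigidity for surfaces of nonpositive curvature.
\newblock {\em Comment. Math. Helv.}, 65:150--169, 1990.

\bibitem[CEK96]{CEK}
C.~Croke, P.~Eberlein, and B.~Kleiner.
\newblock Conjugacy and rigidity for nonpositively curved manifolds of higher rank.
\newblock {\em Topology}, 35:273--286, 1996.

\bibitem[CFF92]{CFF}
C.~Croke, A.~Fathi, and J.~Feldman.
\newblock The marked length-spectrum of a surface of nonpositive curvature.
\newblock {\em Topology}, 31:847--855, 1992.

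\bibitem[CS98]{CS}
C.~Croke and V.~Sharafutdinov.
\newblock Spectral rigidity of a compact negatively curved manifold.
\newblock {\em Topology}, 37:1265--1273, 1998.

\bibitem[DDMO26]{DDMO}
J.~DeWitt, S.~Durham, J.~Marshall Reber, and T.~A. O'Hare.
\newblock A finite Livshits theorem and local length spectrum rigidity.
\newblock arXiv:2609.23762, 2026.

\bibitem[DG75]{DG}
J.~J. Duistermaat and V.~Guillemin.
\newblock The spectrum of positive elliptic operators and periodic bicharacteristics.
\newblock {\em Invent. Math.}, 29:39--79, 1975.

\bibitem[Ebe96]{Eb}
P.~Eberlein.
\newblock {\em Geometry of nonpositively curved manifolds}.
\newblock University of Chicago Press, 1996.

\bibitem[GW84]{GW}
C.~Gordon and E.~Wilson.
\newblock Isospectral deformations of compact solvmanifolds.
\newblock {\em J. Differential Geom.}, 19:241--256, 1984.

\bibitem[GL19]{GL}
C.~Guillarmou and T.~Lefeuvre.
\newblock The marked length spectrum of Anosov manifolds.
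\newblock {\em Ann. of Math. (2)}, 190:321--344, 2019.

\bibitem[GK80]{GK}
V.~Guillemin and D.~Kazhdan.
\newblock Some inverse spectral results for negatively curved 2-manifolds.
\newblock {\em Topology}, 19:301--312, 1980.

\bibitem[Ham99]{Ham99}
U.~Hamenst\"adt.
\newblock Cocycles, symplectic structures and intersection.
\newblock {\em Geom. Funct. Anal.}, 9:90--140, 1999.

\bibitem[H\"or85]{Hor}
L.~H\"ormander.
\newblock {\em The analysis of linear partial differential operators III}.
\newblock Springer, 1985.

\bibitem[Kuw80]{Kuw}
R.~Kuwabara.
\newblock On the characterization of flat metrics by the spectrum.
\newblock {\em Comment. Math. Helv.}, 55:427--444, 1980.

\bibitem[LY72]{LY}
H.~B. Lawson and S.-T. Yau.
\newblock Compact manifolds of nonpositive curvature.
\newblock {\em J. Differential Geom.}, 7:211--228, 1972.

\bibitem[Ma\~n97]{Mane}
R.~Ma\~n\'e.
\newblock Lagrangian flows: the dynamics of globally minimizing orbits.
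\newblock {\em Bol. Soc. Brasil. Mat.}, 28:141--153, 1997.

\bibitem[NW22]{NW}
T.~Nguyen and S.~Wang.
\newblock Marked length spectrum rigidity for relatively hyperbolic groups.
\newblock arXiv:2207.05296, 2022.

\bibitem[Ota90]{Otal}
J.-P. Otal.
\newblock Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative.
\newblock {\em Ann. of Math. (2)}, 131:151--162, 1990.

\bibitem[PSU15]{PSU}
G.~P. Paternain, M.~Salo, and G.~Uhlmann.
\newblock Invariant distributions, Beurling transforms and tensor tomography in higher dimensions.
\newblock {\em Math. Ann.}, 363:305--362, 2015.

\bibitem[Vig80]{Vig}
M.-F. Vign\'eras.
\newblock Vari\'et\'es riemanniennes isospectrales et non isom\'etriques.
\newblock {\em Ann. of Math. (2)}, 112:21--32, 1980.

\bibitem[WXY24]{WXY}
R.~Wan, X.~Xu, and W.~Yang.
\newblock Marked length spectrum rigidity in groups with contracting elements.
\newblock arXiv:2402.10165, 2024.

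\end{thebibliography}

\end{document}
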